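\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathbf i}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Vol}{\mathrm{Vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\bf Asymptotics and Borel summation of Turaev--Viro invariants with complex index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the $\mathrm U_{q\tilde q}\mathfrak{sl}(2;\mathbb R)$ Turaev--Viro state integrals of hyperbolic $3$-manifolds with totally geodesic boundary to all $b$ with $\Re b>0.$ For manifolds with an ideal triangulation whose edge valences exceed a universal constant, we prove the volume conjecture for these integrals in every direction of the half-plane and to all orders. The invariant is then exactly the Borel sum of its asymptotic series, and at $b^2=-\frac2r$ this series is that of the original Turaev--Viro invariants. For an arbitrary geometric triangulation, we prove the expansion in a sector and reduce the other directions to a single upper bound.
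\end{abstract}

\tableofcontents

\section{Introduction}

Liu, Ming, Sun, Wu and Yang\,\cite{LMSWY} assembled the $b$-$6j$ symbols into invariants $\TV_b(M)$ of hyperbolic $3$-manifolds with totally geodesic boundary. For real $b\to0,$ they showed that $\TV_b(M)$ decays like $e^{-\Vol(M)/\pi b^2},$ with a coefficient given by the adjoint twisted Reidemeister torsion of the double of $M.$ The original Turaev--Viro invariants $\TV_r(M)$ should instead grow like $e^{r\Vol(M)/2\pi}.$ This is the conjecture of Chen and Yang\,\cite{CY}, which Meng, Wu and Yang\,\cite{MWY} proved for manifolds with a one-edge ideal triangulation. The two rates agree formally when $b^2=-\frac2r,$ so a comparison of the two theories must pass through complex $b.$ Meng and Yang\,\cite{MY} introduced the $b$-$6j$ symbols with $\Re b>0$ and found the asymptotics of one symbol parametrized by dihedral angles, unconditionally for $|\arg b|\leqslant\frac\pi4$ and under a Geometric Hypothesis beyond. They proposed extending the $3$-manifold invariants to complex $b$ and relating them to $\TV_r(M).$

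Here we construct this extension (Proposition \ref{conv}). For all manifolds with an ideal triangulation of large edge valence, we determine its asymptotics in the whole half-plane (Theorem \ref{main}) and give an exact relation with $\TV_r(M)$ (Theorem \ref{root}). No Geometric Hypothesis is needed, and the rays $\arg b=\pm\frac\pi4$ of the complex Liouville string\,\cite{CEMR} are included. On those rays, Chandra, Liska and Post\,\cite{CLP} have made saddle point computations for several cone manifolds. The equality of state integrals with Borel sums was conjectured for hyperbolic knots by Garoufalidis, Gu and Mari\~no\,\cite{GGM}, and proved for the knots $4_1$ and $5_2$ by Fantini and Wheeler\,\cite{FW}.

\subsection{State integrals with complex index}

Let $\Re b>0$ and $Q=b+b^{-1}.$ For $0<\Re z<\Re Q,$ the double sine function is given by
\begin{equation}\label{Sb}
\log S_b(z)=\int_{\mathbb R+\ii0}\frac{\sinh\big((\frac Q2-z)t\big)}{4t\sinh(\frac{bt}2)\sinh(\frac t{2b})}\,dt,
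\end{equation}
and its square root is defined by this logarithm. For $\boldsymbol y\in\mathbb C^6$ we use the linear forms
\begin{gather*}
\tau_1=y_1+y_2+y_3,\quad\tau_2=y_1+y_5+y_6,\quad\tau_3=y_2+y_4+y_6,\quad\tau_4=y_3+y_4+y_5,\\
\eta_1=y_1+y_2+y_4+y_5,\quad\eta_2=y_1+y_3+y_4+y_6,\quad\eta_3=y_2+y_3+y_5+y_6,\quad\eta_4=0.
\end{gather*}
For $\boldsymbol P\in\mathbb R^6,$ let $t_i=\frac{3Q}2+\ii\tau_i(\boldsymbol P)$ and $q_j=2Q+\ii\eta_j(\boldsymbol P).$ The complex $b$-$6j$ symbol of \cite{MY} with entries $\frac Q2+\ii P_k$ is
\begin{equation}\label{6j}
\{\boldsymbol P\}_b=\prod_{i,j=1}^4S_b(q_j-t_i)^{-\frac12}\int_\Gamma\prod_{i=1}^4S_b(u-t_i)\prod_{j=1}^4S_b(q_j-u)\,\frac{du}{\ii},
\end{equation}
where $\Gamma$ is an upward vertical line with $\frac32\Re Q<\Re u<2\Re Q.$ We have normalized the measure to be real.

Let $M$ be a compact orientable $3$-manifold with non-empty boundary, and let $\mathcal T$ be an ideal triangulation of $M$ with set of edges $E$ and set of tetrahedra $T.$ The \emph{valence} $d_e$ of $e\in E$ is the number of edges of tetrahedra that are glued to $e.$ We number the edges of each $\Delta\in T$ so that the triples in $\tau_1,\dots,\tau_4$ are its faces. For a function $\boldsymbol P$ on $E,$ the six values on $\Delta$ are denoted by $\boldsymbol P_\Delta.$

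\begin{definition}
The \emph{state integral with complex index} $b$ of $(M,\mathcal T)$ is
$$\TV_b(M,\mathcal T)=\int_{\mathbb R_{>0}^E}\prod_{e\in E}4\sinh(2\pi bP_e)\sinh\Big(\frac{2\pi P_e}b\Big)\prod_{\Delta\in T}\{\boldsymbol P_\Delta\}_b\,d\boldsymbol P.$$
\end{definition}

For real $b$ this is the integral of \cite{LMSWY}, up to the normalization of the measures. An \emph{angle structure} assigns positive angles to the edges of the tetrahedra, with sum less than $\pi$ at each vertex of each tetrahedron and sum $2\pi$ around each $e\in E.$ We call $\mathcal T$ \emph{geometric} if it is realized by non-degenerate truncated hyperideal tetrahedra in a hyperbolic metric on $M$ with totally geodesic boundary. The dihedral angles then form an angle structure.

\begin{proposition}\label{conv}
If $\mathcal T$ has an angle structure, then $\TV_b(M,\mathcal T)$ converges absolutely and is holomorphic on $\Re b>0.$ For each $\delta>0$ there is a $C$ such that $|\TV_b(M,\mathcal T)|\leqslant e^{C/|b|^2}$ when $|b|\leqslant1$ and $|\arg b|\leqslant\frac\pi2-\delta.$
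\end{proposition}

In particular, two such triangulations that give the same integral for real $b$ do so for all $b.$

\subsection{Asymptotics of the state integrals}

Throughout, $\hbar=b^2$ and $\theta=\arg b.$ We write $f(\hbar)\sim\sum c_n\hbar^n$ on a set of values of $\hbar$ if there is a $C$ such that, on this set and for all $n\geqslant0,$
$$\Big|f(\hbar)-\sum_{k<n}c_k\hbar^k\Big|\leqslant C^{n+1}n!\,|\hbar|^n.$$
We call this a \emph{Gevrey expansion}.

\begin{theorem}\label{sector}
Let $\mathcal T$ be geometric.
\begin{enumerate}[(1)]
\item There are numbers $c_0\neq0,c_1,c_2,\dots$ and $\theta_0>0$ such that, for $|b|\leqslant1$ and $|\arg b|\leqslant\theta_0,$
\begin{equation}\label{expn}
e^{\frac{\Vol(M)}{\pi b^2}}\,\TV_b(M,\mathcal T)\sim\sum_{n=0}^\infty c_nb^{2n}.
\end{equation}
\item The expansion \eqref{expn} holds for every $\theta_0<\frac\pi2$ if and only if
\begin{equation}\label{crit}
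\limsup_{\theta\to\frac\pi2^-}\ \limsup_{b\to0,\ \arg b=\theta}\ \pi|b|^2\log|\TV_b(M,\mathcal T)|\leqslant\Vol(M).
\end{equation}
\end{enumerate}
\end{theorem}

Our main result is as follows.

\begin{theorem}\label{main}
There is a universal constant $d_0$ with the following property. Suppose that $d_e\geqslant d_0$ for all $e\in E.$ Then $\mathcal T$ is geometric and is the Kojima decomposition of $M,$ so that $\TV_b(M)=\TV_b(M,\mathcal T)$ is a topological invariant. Moreover:
\begin{enumerate}[(1)]
\item The expansion \eqref{expn} holds for every $\theta_0<\frac\pi2.$ In particular, as $b\to0$ in any direction of the half-plane $\Re b>0,$
$$\TV_b(M)=c_0\,e^{-\frac{\Vol(M)}{\pi b^2}}\Big(1+O\big(b^2\big)\Big).$$
\item The Borel transform $B(\zeta)=\sum_{n\geqslant0}c_{n+1}\frac{\zeta^n}{n!}$ continues holomorphically to $\Re\zeta>0,$ and for every $b$ with $\Re b>0,$
$$\TV_b(M)=e^{-\frac{\Vol(M)}{\pi b^2}}\bigg(c_0+\int_{b\,\mathbb R_{>0}}e^{-\zeta/b^2}B(\zeta)\,d\zeta\bigg).$$
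\end{enumerate}
\end{theorem}

As $c_0$ does not depend on the direction, it is the torsion coefficient computed in \cite{LMSWY} for real $b.$

Let $\TV_r(M)$ be the Turaev--Viro invariant at $q=e^{2\pi\ii/r}$ with $r$ odd, normalized as in \cite{MWY}; the definition is recalled in Section \ref{secroot}. Let
$$\mathcal D_r=(-1)^{\frac{r+1}2}\frac{\sqrt{r/2}}{\sin(2\pi/r)}.$$

\begin{theorem}\label{root}
Under the assumption of Theorem \ref{main}, and with the same coefficients $c_n,$
$$\frac{e^{-\frac r{2\pi}\Vol(M)}\,\TV_r(M)}{|H_2(M;\mathbb Z/2)|\ \mathcal D_r^{\chi(M)}}\sim\sum_{n=0}^\infty c_n\Big(-\frac2r\Big)^n.$$
Hence $\TV_b(M),$ for all $\Re b>0,$ is obtained from the sequence $\TV_r(M)$ by Borel summation.
\end{theorem}

\begin{remark}
The assumption involves neither the number of edges nor the ratios of the valences. For large $n,$ it covers the more than $n^{cn}$ manifolds with one edge and $n$ tetrahedra\,\cite{FMP}. For those, the leading term of Theorem \ref{root} is the result of \cite{MWY}. We have not computed $d_0.$ We expect \eqref{crit} for every geometric triangulation, but we do not prove it, nor the Chen--Yang conjecture, in that generality.
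\end{remark}

\begin{remark}
Working near the regular ideal octahedron is an idea taken from the root of unity case\,\cite{C,BDKY,Y}; see also \cite{Sh}. Reflection symmetry is used in \cite{MWY} to remove a Fourier coefficient that is too large, and it plays that role here as well. For complex $b$ we need three further ingredients: a Phragm\'en--Lindel\"of argument, a bound on the square of a $6j$ symbol valid for all real angles, and an analysis of the lattice of octahedral points that the contour approaches as $\theta\to\frac\pi2.$
\end{remark}

\section{State integrals with complex index}

\subsection{Proof of Proposition \ref{conv}}

Let $\Lambda$ be the holomorphic extension of the Lobachevsky function $-\int_0^x\log(2\sin t)\,dt$ from $(0,\pi)$ to $\mathbb C\smallsetminus\big((-\infty,0]\cup[\pi,\infty)\big).$ For $\pm\Im x\geqslant0,$
\begin{equation}\label{Lam}
\Lambda(x)=\pm\frac\ii2\Big(\big(x-\tfrac\pi2\big)^2-\tfrac{\pi^2}{12}-\mathrm{Li}_2\big(e^{\pm2\ii x}\big)\Big).
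\end{equation}
Let $L_b=\ii b\,\mathbb R,$ oriented by $\mathbb R,$ and let
$$s_\hbar(x)=S_b\Big(\frac x{\pi b}+\frac b2\Big).$$
The functional equations of $S_b$ read
\begin{equation}\label{FE}
s_\hbar(x)s_\hbar(\pi-x)=1,\qquad s_\hbar(x+\pi)=2\cos(x/\hbar)\,s_\hbar(x).
\end{equation}
We need the following variant of \cite[Proposition 3.1]{MY}.

\begin{lemma}\label{est}
\begin{enumerate}[(1)]
\item Let $J\subset(0,\pi)$ be compact and $\delta>0.$ Uniformly for $|\theta|\leqslant\frac\pi2-\delta$ and $x\in J+L_b,$
$$\log s_\hbar(x)=-\frac{\Lambda(x)}{\pi\hbar}+O(|\hbar|).$$
\item Uniformly for $|\arg\hbar|\leqslant\frac\pi4$ and for $x$ in a compact subset of $0<\Re x<\pi,$ the function $\log s_\hbar(x)+\frac{\Lambda(x)}{\pi\hbar}$ has a Gevrey expansion in odd powers of $\hbar.$
\end{enumerate}
\end{lemma}

\begin{proof}
Substituting $t=2\pi bp$ in \eqref{Sb} gives
$$\log s_\hbar(x)=\frac1{\pi\hbar}\int\frac{\sinh((\pi-2x)p)}{4p^2\sinh(\pi p)}\cdot\frac{\pi\hbar p}{\sinh(\pi\hbar p)}\,dp$$
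along $e^{-\ii\theta}\mathbb R,$ indented at $0.$ For $x\in J+L_b,$ the first factor decays exponentially, uniformly in $x$ and $\theta,$ and its integral is $-\Lambda(x)$ by the Residue Theorem and \eqref{Lam}. On a closed double sector that avoids the imaginary axis, $w/\sinh w$ differs from its Taylor polynomial of degree $2n-2$ by at most $C^n|w|^{2n}.$ The case $n=1$ gives (1).

For (2), rotate the contour to $\mathbb R$ for real $x,$ and continue analytically to the strip. The remainder is then at most $C^n|\hbar|^{2n-1}\int_{\mathbb R}|p|^{2n-2}e^{-c|p|}dp,$ as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conv}]
For fixed $\kappa\in(0,1),$ we have uniformly in $t\in\mathbb R$
$$\log|S_b(\kappa Q+\ii t)|=-\tfrac\pi2(1-2\kappa)\Re Q\,|t|+O\big(|b|^{-2}\big).$$
For small $b$ with $|\theta|\leqslant\frac\pi2-\delta,$ this follows from Lemma \ref{est} (1) and \eqref{Lam}. For $b$ in a compact set, it follows from \cite[Lemma 2.1]{MY} and $S_b(z)S_b(Q-z)=1.$

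Take $u=\frac{(3+\kappa)Q}2+\ii\sigma$ in \eqref{6j}. Then
$$|\{\boldsymbol P\}_b|\leqslant e^{C/|b|^2}\int_{\mathbb R}e^{-\frac\pi2\Re Q\,G_\kappa(\sigma)}d\sigma,\qquad G_\kappa(\sigma)=(1-\kappa)\sum_i|\sigma-\tau_i|+\kappa\sum_j|\sigma-\eta_j|.$$
We have $G_\kappa\geqslant\kappa|\sigma|,$ and by the triangle inequality
\begin{align*}
G_\kappa&\geqslant\kappa(\eta_1+\eta_2-\eta_3-\eta_4)=2\kappa(P_1+P_4),\\
G_{1/2}&\geqslant\tfrac12(\tau_1+\eta_1+\eta_2+\eta_3-\tau_2-\tau_3-\tau_4-\eta_4)=P_1+P_2+P_3.
\end{align*}
The same inequalities hold for the other pairs of opposite edges and the other faces. Taking $\kappa$ close to $1$ or $\kappa=\frac12,$ we obtain for each $\epsilon>0$ and all $\boldsymbol P\in\mathbb R^6_{\geqslant0}$
\begin{equation}\label{decay}
|\{\boldsymbol P\}_b|\leqslant e^{C_\epsilon/|b|^2}\exp\Big(-(1-\epsilon)\Re Q\sum_k\vartheta_kP_k\Big),
\end{equation}
whenever $\boldsymbol\vartheta$ is $\pi$ on two opposite edges, or $\frac\pi2$ on the edges of a face, and is zero elsewhere.

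Consider the polytope of all $\boldsymbol\vartheta\geqslant0$ with sum at most $\pi$ at each vertex. It is $\pi$ times the fractional matching polytope of $K_4.$ Its vertices are these seven vectors, the origin, and $\pi$ times the coordinate vectors. Hence \eqref{decay} holds on the whole polytope.

An angle structure multiplied by a constant slightly larger than $1$ still lies in this polytope in each tetrahedron, and the edge weight is at most $4e^{2\pi\Re Q\,P_e}.$ The integrand is therefore bounded by $e^{C/|b|^2}e^{-c\Re Q\sum P_e}$ with $c>0.$ All the assertions follow.
\end{proof}

\subsection{The integrand in rescaled variables}

Put $\boldsymbol y=\pi\ii b\boldsymbol P$ and $u=\frac{7Q}4+\frac\xi{\pi b}.$ For $i,j\in\{1,2,3,4\},$ let
$$x_i=\tfrac\pi4+\xi-\tau_i(\boldsymbol y),\qquad x_{4+j}=\tfrac\pi4+\eta_j(\boldsymbol y)-\xi,\qquad x_{ij}=x_i+x_{4+j}.$$
The sixteen $x_{ij}$ split into four groups, one for each face. The group of the face $(1,2,3)$ consists of
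\begin{equation}\label{face}
\tfrac\pi2-y_1-y_2-y_3,\quad\tfrac\pi2-y_1+y_2+y_3,\quad\tfrac\pi2+y_1-y_2+y_3,\quad\tfrac\pi2+y_1+y_2-y_3.
\end{equation}
The $6j$ symbol becomes
$$W_b(\boldsymbol y)=\frac1{\pi\ii b}\int_{L_b}K_\hbar(\boldsymbol y,\xi)\,d\xi,\qquad K_\hbar=\prod_{k=1}^8s_\hbar\Big(x_k-\frac{\pi\hbar}4\Big)\prod_{i,j}s_\hbar(x_{ij})^{-\frac12}.$$
By the reflection symmetry \cite[Proposition 2.3]{MY}, $W_b$ is even in each $y_k.$ Together with $S_{\bar b}(\bar z)=\overline{S_b(z)},$ this gives $\TV_{\bar b}=\overline{\TV_b}.$ It also gives
\begin{align}
\TV_b(M,\mathcal T)&=\frac1{(2\pi\ii b)^{|E|}}\int_{L_b^E}\prod_e\Big(-4\sin2y_e\,\sin\frac{2y_e}\hbar\Big)\prod_\Delta W_b(\boldsymbol y_\Delta)\,d\boldsymbol y\label{Z1}\\
&=\frac1{(2\pi\ii b)^{|E|}}\int_{L_b^E}\prod_e\Big(-4\ii\sin2y_e\ e^{-2\ii y_e/\hbar}\Big)\prod_\Delta W_b(\boldsymbol y_\Delta)\,d\boldsymbol y.\label{Z2}
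\end{align}
Define
$$U(\boldsymbol y,\xi)=\sum_{k=1}^8\Lambda(x_k)-\frac12\sum_{i,j}\Lambda(x_{ij}).$$
By Lemma \ref{est} (2), $e^{U/\pi\hbar}K_\hbar$ has a Gevrey expansion with non-vanishing leading term, locally uniformly where all the arguments lie in $0<\Re x<\pi.$

\section{From the real axis to a sector}

We use two known results. The first is the analytic form of the saddle point method.

\begin{proposition}[{\cite[Section 2]{Sj}}]\label{saddle}
Let $F(x,p)$ and $G_\hbar(x,p)$ be holomorphic near $(0,0)\in\mathbb C^n\times\mathbb C^m,$ and let $G_\hbar$ have a uniform Gevrey expansion for $\hbar$ in a closed sector. Suppose that $F(\cdot,0)$ has a non-degenerate critical point at $0,$ and let $F_c(p)$ be the nearby critical value of $F(\cdot,p).$ Let $S$ be a small ball around $0$ in a real $n$-dimensional subspace, on which $\Re(F(\cdot,0)/\hbar)$ has positive definite Hessian. Then
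$$\hbar^{-\frac n2}e^{F_c(p)/\hbar}\int_Se^{-F(x,p)/\hbar}G_\hbar(x,p)\,dx$$
has a Gevrey expansion, uniformly for small $p.$ Its coefficients are given by formal Gaussian integration at the critical point.
\end{proposition}

\begin{proposition}[{\cite{LMSWY}; see also \cite{MU}}]\label{cov}
Let $\Delta$ be a truncated hyperideal tetrahedron with edge lengths $2\ell_k$ and dihedral angles $\vartheta_k.$ Then $U(\ii\boldsymbol\ell,\cdot)$ has a unique critical point $\xi^*$ with $|\Re\xi^*|<\frac\pi4,$ and
$$U(\ii\boldsymbol\ell,\xi^*)=\Vol(\Delta)+\sum_k\vartheta_k\ell_k.$$
By the Schl\"afli formula, the derivative of this function in $\ell_k$ is $\vartheta_k.$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{sector}]
First let $b$ be real. As in \cite{LMSWY}, the argument rests on convexity. In \eqref{Z2}, put $\boldsymbol y=\ii\boldsymbol\ell,$ and move the contour of each $\xi_\Delta$ to the vertical line through the critical point of the geometric tetrahedron $\Delta.$ The phase is
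$$\Phi(\boldsymbol\ell,\boldsymbol\xi)=\sum_\Delta U(\ii\boldsymbol\ell_\Delta,\xi_\Delta)-2\pi\sum_e\ell_e.$$
The angles add up to $2\pi$ around each edge. So by Proposition \ref{cov}, the hyperbolic metric gives a critical point of $\Phi$ on the contour, with value $\Vol(M).$ For real $x$ and $h,$
$$\frac{\partial^2}{\partial h^2}\Re\Lambda(x+\ii h)=\frac{\sin2x}{\cosh2h-\cos2x}.$$
On the contour, $0<\Re x_k<\frac\pi2$ and $\Re x_{ij}=\frac\pi2,$ and the numbers $\Im x_k$ determine the point. Hence $\Re\Phi$ has positive definite Hessian everywhere. It thus has a unique minimum and grows at least linearly.

By Lemma \ref{est} (1), the integrand is $e^{-\Phi/\pi\hbar}$ times a factor of at most exponential growth, uniformly in $\hbar.$ So the complement of any neighborhood of the critical point contributes an exponentially small relative error. The prefactor is a constant times $b^{-|E|-|T|},$ and Proposition \ref{saddle} gives \eqref{expn} for real $b,$ with $c_0\neq0.$
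\medskip

We now leave the real axis. Let $g$ be holomorphic on $|\arg\hbar|<\pi,$ with $|g|\leqslant e^{C/|\hbar|}$ near $0$ on closed subsectors. Its indicator is
$$k_g(\varphi)=\limsup_{t\to0^+}\pi t\log|g(te^{\ii\varphi})|.$$
By the Phragm\'en--Lindel\"of theory\,\cite[Chapter 5]{B}, $k_g$ is continuous or identically $-\infty,$ and the upper bound it provides is locally uniform in $\varphi.$ Moreover, for $\varphi_1<\varphi<\varphi_2<\varphi_1+\pi,$
\begin{equation}\label{trig}
k_g(\varphi)\sin(\varphi_2-\varphi_1)\leqslant k_g(\varphi_1)\sin(\varphi_2-\varphi)+k_g(\varphi_2)\sin(\varphi-\varphi_1).
\end{equation}
By Proposition \ref{conv}, this applies to the left hand side $f(\hbar)$ of \eqref{expn}.

The Borel transform $B$ converges on some disk $|\zeta|\leqslant\epsilon.$ Let
$$f_\psi(\hbar)=c_0+\int_0^{\epsilon e^{\ii\psi}}e^{-\zeta/\hbar}B(\zeta)\,d\zeta.$$
Then $f_\psi\sim\sum c_n\hbar^n$ on closed subsectors of $|\arg\hbar-\psi|<\frac\pi2.$ Let $\mathcal J\subset(-\pi,\pi)$ be the set of $\varphi$ such that $f\sim\sum c_n\hbar^n$ near $0$ on the ray $\arg\hbar=\varphi.$ A function has Gevrey expansion zero exactly when it is exponentially small. So for $|\varphi-\psi|<\frac\pi2,$
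\begin{equation}\label{J}
\varphi\in\mathcal J\quad\text{if and only if}\quad k_{f-f_\psi}(\varphi)<0.
\end{equation}
Thus $\mathcal J$ is open, and the expansion is uniform over compact subsets of $\mathcal J.$ Since $0\in\mathcal J,$ this proves (1).

In (2), the necessity of \eqref{crit} is clear. Conversely, \eqref{crit} says that $\limsup_{\varphi\to\pi}k_f(\varphi)\leqslant0.$ In \eqref{trig}, fix a small $\varphi_1>0,$ so that $k_f(\varphi_1)=0,$ and let $\varphi_2\to\pi.$ This gives $k_f\leqslant0$ on $[0,\pi),$ and by conjugation on $(-\pi,\pi).$

Let $\psi\in(-\pi,\pi)$ be a limit point of $\mathcal J.$ Then $k_{f-f_\psi}\leqslant0$ near $\psi,$ and by \eqref{J} it is negative at some nearby point. By \eqref{trig}, it is negative at $\psi.$ So $\mathcal J$ is also closed, and $\mathcal J=(-\pi,\pi).$
\end{proof}

\section{Asymptotics near the imaginary axis}

In this section we prove \eqref{crit} for large valences. Let $N=\frac1{\pi|\hbar|},$ and let $v_8=8\Lambda(\frac\pi4)$ be the volume of the regular ideal octahedron.

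Suppose that $X$ and a real quantity $t$ depend on $b$ and on further variables. We write
$$X\preceq t$$
if for each $\epsilon>0,$ for each fixed $\theta$ sufficiently close to $\frac\pi2,$ and then for all sufficiently small $|b|,$ we have $|X|\leqslant e^{N(t+\epsilon)}$ uniformly in the further variables. Powers of $N$ and constants depending on $\theta$ do not affect this relation. For $\boldsymbol y\in\mathbb C^6$ we write $\boldsymbol h=\Im\boldsymbol y$ and $\|\boldsymbol h\|=\sum|h_k|.$

\subsection{Properties of the relevant functions}

For real $x$ and $h,$ let
$$\lambda(x+\ii h)=\sum_{n\geqslant1}\frac{\sin2nx}{2n^2}e^{-2n|h|},\qquad\text{and put}\qquad\tilde U(\boldsymbol y,\xi)=\sum_k\lambda(x_k)-\frac12\sum_{i,j}\lambda(x_{ij}).$$
The function $\lambda$ is odd, $\pi$-periodic, bounded and uniformly continuous. It is harmonic off $\mathbb R,$ and on $\mathbb R$ it is the usual Lobachevsky function. From \eqref{Lam} we get
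\begin{align}
\Re\Lambda(x)&=\lambda(x)+\big(\tfrac\pi2-\Re x\big)|\Im x|,\label{ht1}\\
\Re\big(-e^{-2\ii\theta}\Lambda(x)\big)&=\lambda(x)-\big(\tfrac\pi2-x_0\big)|\Im x|+O(\cos\theta)\quad\text{for }x\in x_0+L_b,\ x_0\in(0,\pi).\label{ht2}
\end{align}
The error in \eqref{ht2} is uniform in $x,$ because the term quadratic in $x-x_0$ is purely imaginary and the dilogarithm is bounded.

\begin{lemma}\label{height}
For $\boldsymbol y\in L_b^6$ and $\xi\in L_b,$ we have $K_\hbar(\boldsymbol y,\xi)\preceq\tilde U(\boldsymbol y,\xi)-\frac13\|\boldsymbol h\|-\frac14|\Im\xi|.$
\end{lemma}

\begin{proof}
By Lemma \ref{est} (1), \eqref{ht2} and $\Lambda'(x)=O(1+|x|),$
\begin{equation}\label{ht3}
\frac1N\log|K_\hbar|=\tilde U-\frac\pi4\sum_k|\Im x_k|+O(\cos\theta)+O_\theta\Big(\frac{1+\sum_k|\Im x_k|}N\Big).
\end{equation}
We have $2y_1=\eta_1+\eta_2-\tau_3-\tau_4=\tau_1+\tau_2-\eta_3-\eta_4,$ and similarly for the other edges. So $\sum_k|\Im x_k|\geqslant4\max|h_k|\geqslant\frac23\|\boldsymbol h\|.$ Also $|\Im x_8|=|\Im\xi|.$ Since $\frac\pi4>\frac12+\frac14,$ the lemma follows.
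\end{proof}

The function $\tilde U$ does take values larger than $v_8.$ We avoid them by estimating $W_b(\boldsymbol y)^2=W_b(\boldsymbol y)W_b(-\boldsymbol y).$ Let
$$\mathcal L=\Big\{\tfrac\pi2\boldsymbol n\ \Big|\ \boldsymbol n\in\mathbb Z^6\text{ has an even sum on each face}\Big\}.$$
All $\tau_i$ and $\eta_j$ take values in $\pi\mathbb Z$ on $\mathcal L,$ so $\tilde U$ is $\mathcal L$-periodic in $\boldsymbol y.$

\begin{lemma}\label{oct}
For all $(\boldsymbol y,\xi,\xi')\in\mathbb C^8,$ we have $\tilde U(\boldsymbol y,\xi)+\tilde U(-\boldsymbol y,\xi')\leqslant2v_8.$ At a real point, equality implies $\boldsymbol y\in\mathcal L.$
\end{lemma}

\begin{proof}
For $a\in\mathbb R$ and $\gamma\in[0,\pi],$
\begin{equation}\label{pair}
\lambda(a)+\lambda(\gamma-a)\leqslant2\lambda\big(\tfrac\gamma2\big).
\end{equation}
Both sides vanish for $\gamma\in\{0,\pi\}.$ Otherwise the derivative $\log|\sin(\gamma-a)/\sin a|$ changes sign only at $a\equiv\frac\gamma2$ and $a\equiv\frac{\gamma+\pi}2$ modulo $\pi,$ and the first of these is the unique maximum.

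In $\tilde U(\boldsymbol y,\xi)+\tilde U(-\boldsymbol y,\xi')$ the terms $\lambda(x_{ij})$ cancel. At a real point, choose $\gamma\in[0,\pi]$ congruent to $\frac\pi2+\xi+\xi'.$ The remaining sixteen arguments form four pairs with sum $\gamma$ and four pairs with sum $\pi-\gamma,$ modulo $\pi.$ By \eqref{pair} and the strict concavity of $\lambda$ on $[0,\frac\pi2],$ the total is at most
$$8\lambda\big(\tfrac\gamma2\big)+8\lambda\big(\tfrac{\pi-\gamma}2\big)\leqslant2v_8.$$
Equality forces every $x_k\equiv\frac\pi4.$ Then $\xi,$ $\tau_i$ and $\eta_j$ lie in $\pi\mathbb Z,$ and $\boldsymbol y\in\mathcal L.$

For $p,p'\in\mathbb R^8,$ the value of the sum at $p+\kappa p'$ is a bounded harmonic function of $\kappa$ on the upper half-plane, continuous up to the boundary. The maximum principle gives the inequality at $\kappa=\ii.$
\end{proof}

We next describe the symbol near $\boldsymbol y=0.$ For $|\arg(-\hbar)|\leqslant\frac\pi4,$ let $s_\hbar^*=1/s_{-\hbar},$ and let $K^*_\hbar$ be $K_\hbar$ with $s_\hbar$ replaced by $s^*_\hbar.$ The series in Lemma \ref{est} (2) is odd, so $e^{U/\pi\hbar}K^*_\hbar$ has the same Gevrey expansion as $e^{U/\pi\hbar}K_\hbar.$ Since $\Lambda''(\frac\pi4)=-1$ and $\Lambda''(\frac\pi2)=0,$
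\begin{equation}\label{Taylor}
U(\boldsymbol z,\zeta)=v_8-\sum_kz_k^2-4\Big(\zeta-\frac12\sum_kz_k\Big)^2+\text{higher order terms}.
\end{equation}
For small $\boldsymbol z,$ let $V(\boldsymbol z)$ be the value of $U(\boldsymbol z,\cdot)$ at its critical point near $0.$ Let $b$ be the square root of $\hbar$ in the upper half-plane, and for a small $\rho_1>0$ put
$$w^0_\hbar(\boldsymbol z)=\frac1{\pi\ii b}\int_{\rho_1}^{-\rho_1}K^*_\hbar(\boldsymbol z,\zeta)\,d\zeta.$$

\begin{lemma}\label{local}
There are universal constants $0<\rho_1\leqslant\frac18,$ $0<\rho\leqslant\frac1{100}$ and $c'>0$ such that the following hold when all $|z_k|\leqslant3\rho.$
\begin{enumerate}[(1)]
\item On the rectangle $|\Re\zeta|\leqslant\rho_1,$ $|\Im\zeta|\leqslant\frac{\rho_1}2,$ we have $\Re U(\boldsymbol z,\zeta)\leqslant v_8+2\rho_1^2.$ On its vertical sides, $\Re U(\boldsymbol z,\zeta)\leqslant v_8-2\rho_1^2.$
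\item If $\xi$ is at distance at least $\frac{\rho_1}8$ from $\pi\mathbb Z,$ then $\tilde U(\boldsymbol z,\xi)-\frac18|\Im\xi|\leqslant v_8-c'.$
\item There is a holomorphic function $w_\hbar(\boldsymbol z),$ even in each $z_k,$ with
$$e^{V/\pi\hbar}w_\hbar\sim\sum g_n(\boldsymbol z)\hbar^n\qquad\text{and}\qquad e^{V/\pi\hbar}(w_\hbar-w^0_\hbar)=O\big(e^{-2c'N}\big).$$
For real $b$ and imaginary $\boldsymbol z,$ the function $e^{V/\pi\hbar}W_b$ has the same expansion. Also $|V-v_8|\leqslant c'.$
\item If $0\leqslant\ell_k\leqslant\rho$ and $|\Im z_k|\leqslant\ell_k+|h_k|$ for all $k,$ then $V(\ii\boldsymbol\ell)\geqslant v_8$ and
$$\Re V(\boldsymbol z)\leqslant V(\ii\boldsymbol\ell)+\frac18\|\boldsymbol h\|-\frac12\sum_k(\Re z_k)^2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $\rho_1$ first, then $c',$ and then $\rho.$ Part (1) follows from \eqref{Taylor}.

For (2), note that $\tilde U(0,\xi)=4\lambda(\frac\pi4+\xi)+4\lambda(\frac\pi4-\xi).$ By \eqref{pair} and the maximum principle, this is less than $v_8$ off $\pi\mathbb Z.$ Periodicity and uniform continuity give (2).

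For (3), Proposition \ref{saddle} gives a Gevrey expansion $\sum g_n\hbar^n$ of $e^{V/\pi\hbar}w^0_\hbar,$ with $g_0\neq0.$ For real $b$ and small imaginary $\boldsymbol z,$ it also applies to $W_b,$ since $\Re U$ is convex along $\xi\in\ii\mathbb R.$ In both cases the coefficients come from substituting $\zeta=\zeta^*+\ii bt$ at the critical point $\zeta^*$ and integrating formally over $t\in\mathbb R.$ So the two series agree. As $W_b$ is even in each variable, so are $V$ and all the $g_n.$ Let $w_\hbar$ be the average of $w^0_\hbar$ over the $64$ changes of sign. Then $e^{V/\pi\hbar}(w_\hbar-w^0_\hbar)$ has Gevrey expansion zero, so it is exponentially small.

For (4), by evenness and \eqref{Taylor}, $V$ is a power series in the $z_k^2$ with real coefficients, starting with $v_8-\sum z_k^2.$ At imaginary points $V$ is real and its gradient is imaginary, and its Hessian is close to $-2$ times the identity. Hence
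$$\Re V(\boldsymbol z)\leqslant V(\ii\Im\boldsymbol z)-\tfrac12\sum(\Re z_k)^2.$$
Finally, $V(\ii\boldsymbol t)$ increases in each $|t_k|,$ with slope at most $9\rho<\frac18.$
\end{proof}

\subsection{The $6j$ symbols near the lattice}

For $\Im\hbar>0,$ let $D(x)=\prod_{n\geqslant0}\big(1+e^{-2\ii(x+n\pi)/\hbar}\big).$ The product formula \cite[Proposition 2.6]{MY} reads
$$s_\hbar(x)=\frac{\mathcal N(x)}{D(x)},\qquad\mathcal N(x)=e^{\frac{\ii(x-\pi/2)^2}{2\pi\hbar}-\frac{\pi\ii}{24}(\hbar+\hbar^{-1})}\prod_{n\geqslant0}\big(1-e^{-2\ii x+(2n+1)\pi\ii\hbar}\big).$$
Applying it to $s^*_\hbar(x)=\overline{s_{-\bar\hbar}(\pi-\bar x)}$ gives $s^*_\hbar(x)=\mathcal N(x)/D(\pi-x).$ By \eqref{FE}, for integers $m\geqslant0,$
\begin{equation}\label{stokes}
\frac{s_\hbar(x+m\pi)}{s^*_\hbar(x)}=e^{\frac{\ii m}\hbar\left(x+\frac{(m-1)\pi}2\right)}\,\frac{D(\pi-x)}{D(x+m\pi)}.
\end{equation}

\begin{lemma}\label{fourier}
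Fix $\theta\in(\frac{3\pi}8,\frac\pi2),$ $x_0\in[\frac\pi4,\frac{3\pi}4],$ $a\in\mathbb R$ and $m\in\mathbb Z.$ On the segment where $x+m\pi\in x_0+L_b$ and $|\Re x-x_0|\leqslant\frac14,$
$$\frac{s_\hbar(x+m\pi-a\hbar)}{s^*_\hbar(x-a\hbar)}=\gamma\,e^{\ii|m|x/\hbar}\Big(1+\sum_{j\in\mathbb Z}\gamma_je^{2\ii jx/\hbar}\Big).$$
Here $\gamma$ and the $\gamma_j$ do not depend on $x,$ and the sum of the absolute values of the terms of the series tends to $0$ uniformly as $|b|\to0.$
\end{lemma}

\begin{proof}
By \eqref{FE} we may replace $(x,x_0,m,a)$ by $(\pi-x,\pi-x_0,-m,-a)$ and invert. So we assume $m\geqslant0.$ Let $\epsilon=\Re x-x_0.$ A direct computation gives
\begin{align*}
\Im\big((x+m\pi)e^{-2\ii\theta}\big)&=-\cot\theta\,\big(m\pi+\epsilon+2x_0\sin^2\theta\big),\\
\Im\big((\pi-x)e^{-2\ii\theta}\big)&=-\cot\theta\,\big(2((m+1)\pi-x_0)\sin^2\theta-m\pi-\epsilon\big).
\end{align*}
Both are negative, since $2\sin^2\theta\geqslant1.$ The shift by $a\hbar$ does not change them. Hence the exponentials in both factors $D$ of \eqref{stokes} have an exponentially small absolute sum, and expanding proves the lemma.
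\end{proof}

On $L_b$ we have $\Im y=-\Re y\cot\theta.$ Call $n\in\mathbb Z$ \emph{low} if $\frac\pi2|n|\cot\theta\leqslant\frac\rho4,$ and for such $n$ let
$$I_n=\big\{y\in L_b\ \big|\ |\Re y-\tfrac\pi2n|\leqslant\rho\big\}.$$
Let $I_\infty$ be the rest of $L_b.$ For $\theta$ close to $\frac\pi2,$ we have $|\Im y|\leqslant\frac\rho3$ on each $I_n$ with $n$ low, and $I_\infty$ is at distance at least $\frac\rho8$ from $\frac\pi2\mathbb Z.$ A product $I_{n_1}\times\dots\times I_{n_6}$ is called \emph{octahedral} if all $n_k$ are finite and $\frac\pi2\boldsymbol n\in\mathcal L.$

\begin{proposition}\label{struct}
There is a universal $c>0$ such that, on each product $I_{n_1}\times\dots\times I_{n_6},$
$$W_b(\boldsymbol y)=w_\hbar(\boldsymbol z)A(\boldsymbol z)+R(\boldsymbol y),\qquad R\preceq v_8-c-\tfrac14\|\boldsymbol h\|,$$
where the first term is present only if the product is octahedral. In that case $\boldsymbol z=\boldsymbol y-\frac\pi2\boldsymbol n,$ and
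$$A(\boldsymbol z)=\sum_{\boldsymbol\nu\in\mathbb Z^6}\alpha_{\boldsymbol\nu}e^{\ii\langle\boldsymbol\nu,\boldsymbol z\rangle/\hbar},\qquad\sum_{\boldsymbol\nu}\big|\alpha_{\boldsymbol\nu}e^{\ii\langle\boldsymbol\nu,\boldsymbol z\rangle/\hbar}\big|\preceq-\tfrac14\|\boldsymbol h\|.$$
Every $\boldsymbol\nu$ that occurs satisfies
\begin{equation}\label{parity}
\nu_k\equiv n_{\bar k}+\phi(F,k)+\phi(F',k)\pmod2.
\end{equation}
Here $\bar k$ is the edge opposite to $k,$ the faces $F$ and $F'$ are those containing $k,$ and the integer $\phi(F,k)$ depends only on $n_k$ and the unordered pair of the other two labels of $F.$
\end{proposition}

\begin{proof}
Suppose first that the product is not octahedral. By Lemma \ref{height} and $W_b(\boldsymbol y)^2=W_b(\boldsymbol y)W_b(-\boldsymbol y),$ we have $W_b\preceq H(\boldsymbol y)-\frac14\|\boldsymbol h\|,$ where
$$H(\boldsymbol y)=\frac12\max_{\xi,\xi'\in\mathbb C}\Big(\tilde U(\boldsymbol y,\xi)+\tilde U(-\boldsymbol y,\xi')-\tfrac18|\Im\xi|-\tfrac18|\Im\xi'|\Big)-\frac1{12}\|\boldsymbol h\|.$$
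The function $H$ is continuous and $\mathcal L$-periodic, and it tends to $-\infty$ as $\|\boldsymbol h\|\to\infty.$ By Lemma \ref{oct}, it is less than $v_8$ off $\mathcal L.$ So $H\leqslant v_8-c$ at distance at least $\frac\rho8$ from $\mathcal L,$ and we take $R=W_b.$

Now let the product be octahedral. For each integer $m$ with $\pi|m|\cot\theta\leqslant\frac{\rho_1}4,$ let $J_m$ be the segment of points $\xi=\pi m+\zeta\in L_b$ with $|\Re\zeta|\leqslant\rho_1.$ On it, $|\Im\zeta|\leqslant\frac{\rho_1}3.$ By Lemma \ref{height} and Lemma \ref{local} (2), the integral outside these finitely many segments can be put into $R.$

On $J_m,$ each argument $x_k$ or $x_{ij}$ at $(\boldsymbol y,\xi)$ differs by a multiple of $\pi$ from its value $x_k'$ or $x_{ij}'$ at $(\boldsymbol z,\zeta).$ Lemma \ref{fourier} gives
\begin{equation}\label{KK}
K_\hbar(\boldsymbol y,\xi)=K^*_\hbar(\boldsymbol z,\zeta)\sum_{\boldsymbol\nu,\mu}\alpha^{(m)}_{\boldsymbol\nu,\mu}\,e^{\ii(\langle\boldsymbol\nu,\boldsymbol z\rangle+\mu\zeta)/\hbar},
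\end{equation}
where $\mu\in\mathbb Z$ and the absolute sum of the series is at most $2|K_\hbar/K^*_\hbar|.$ By \eqref{ht3}, \eqref{ht1} and Lemma \ref{est} (2),
$$\frac{K_\hbar}{K_\hbar^*}\preceq-\sum_k\big(\tfrac{3\pi}4-\Re x'_k\big)|\Im x_k|+\frac12\sum_{i,j}\big(\tfrac\pi2-\Re x'_{ij}\big)|\Im x_{ij}|\leqslant\big(-\tfrac12+24\rho\big)\|\boldsymbol h\|\leqslant-\tfrac14\|\boldsymbol h\|.$$

We check \eqref{parity} for $k=1;$ the other edges are the same. The $x_k$ that depend on $y_1$ are those containing $\tau_1,\tau_2,\eta_1,\eta_2.$ Modulo $2,$ they contribute to $\nu_1$ the value of $\frac1\pi(\eta_1+\eta_2-\tau_1-\tau_2)=\frac2\pi y_4$ at $\frac\pi2\boldsymbol n,$ which is $n_4.$ The four arguments \eqref{face} of a face $F$ containing this edge are shifted by $m_1\pi,\dots,m_4\pi$ with $\sum m_j=0.$ Modulo $2,$ they contribute the integer $\phi(F,1)=-\frac12\sum_j\pm|m_j|,$ where the signs are the coefficients of $y_1.$

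In a term of \eqref{KK} with $\mu\neq0,$ translate $J_m$ vertically by $\frac{\rho_1}6$ in the direction in which $|e^{\ii\mu\zeta/\hbar}|$ decreases, and join the ends by vertical segments. On the translate, the exponential is multiplied by at most $e^{-N\rho_1/2}.$ Since $2\rho_1^2-\frac{\rho_1}2\leqslant-2\rho_1^2,$ Lemma \ref{local} (1) shows that all these terms together contribute a quantity $\preceq v_8-2\rho_1^2-\frac14\|\boldsymbol h\|.$

In the terms with $\mu=0,$ replace the path of $\zeta$ by the real segment from $\rho_1$ to $-\rho_1.$ The error lies on the vertical sides of the rectangle and obeys the same bound. What remains is $w^0_\hbar A,$ with $\alpha_{\boldsymbol\nu}=\sum_m\alpha^{(m)}_{\boldsymbol\nu,0}.$ By Lemma \ref{local} (3), $(w_\hbar^0-w_\hbar)A$ can also be put into $R.$
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Triangulations with all valences at least $10$ are known to be geometric\,\cite{FGH}. We need a bound on the lengths, and include a short proof.

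\begin{lemma}\label{short}
If $d_0$ is large and all $d_e\geqslant d_0,$ then $\mathcal T$ is geometric and is the Kojima decomposition. Its edge lengths $2\ell_e$ satisfy $\ell_e\leqslant\frac{2\pi}{d_e},$ and
\begin{equation}\label{volume}
\Vol(M)=\sum_\Delta V(\ii\boldsymbol\ell_\Delta)-2\pi\sum_e\ell_e.
\end{equation}
\end{lemma}

\begin{proof}
For small positive $\boldsymbol\ell\in\mathbb R^6,$ the Gram matrix with diagonal entries $1$ and off-diagonal entries $-\cosh2\ell_k$ has signature $(3,1).$ So it defines a truncated hyperideal tetrahedron. By Proposition \ref{cov} and the evenness of $V,$ its dihedral angles are $\partial V(\ii\boldsymbol\ell)/\partial\ell_k=2\ell_kp_k(\boldsymbol\ell),$ with $p_k$ continuous and $\frac12\leqslant p_k\leqslant2.$

Consider the map that replaces $\ell_e$ by $\pi/\sum p_k(\boldsymbol\ell_\Delta),$ the sum being over the $d_e$ edges glued to $e.$ It preserves $\prod_e[\frac\pi{2d_e},\frac{2\pi}{d_e}],$ so it has a fixed point. There the angles add up to $2\pi$ around each edge. This gives the hyperbolic metric, and \eqref{volume} follows from Proposition \ref{cov}.

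Each tetrahedron is close to the regular ideal octahedron, so it contains in its interior the point equidistant from its four truncation planes. All tilts are therefore negative, and $\mathcal T$ is the Kojima decomposition by the tilt criterion\,\cite{FP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $d_0\geqslant60$ so large that Lemma \ref{short} applies and gives
\begin{equation}\label{d0}
\ell_e\leqslant\rho\qquad\text{and}\qquad2\pi\ell_e<\min\Big\{\frac c6,\frac{\rho^2}2\Big\}.
\end{equation}
For (1), by Theorem \ref{sector} it suffices to prove that $\TV_b(M)\preceq\Vol(M).$

Split the domain of \eqref{Z1} into products $\prod_eI_{n_e}.$ On each product, apply Proposition \ref{struct} to every tetrahedron and multiply out. The number of resulting terms does not depend on $|b|,$ so we fix one of them. Call a tetrahedron \emph{regular} if it contributes $w_\hbar A,$ and \emph{exceptional} if it contributes $R.$ Call an edge \emph{free} if all tetrahedra containing it are regular. For finite $n_e,$ put $z_e=y_e-\frac\pi2n_e.$

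Fix the variables of the edges that are not free, and expand
$$\Sigma=\prod_e\sin\frac{2y_e}\hbar\prod_{\Delta\text{ regular}}A(\boldsymbol z_\Delta)$$
in monomials $\prod_{e\text{ free}}e^{\ii\nu_ez_e/\hbar}.$ On $L_b$ we have $|e^{\pm2\ii y/\hbar}|\leqslant e^{2\pi N|\Im y|}.$ So the sum of the absolute values of the terms is
\begin{equation}\label{Sig}
\preceq2\pi\sum_e|h_e|-\frac14\sum_{\Delta\text{ regular}}\|\boldsymbol h_\Delta\|.
\end{equation}

We claim that every $\nu_e$ is even. The sine contributes $\pm2.$ Going around $e,$ each triangle is shared by two consecutive tetrahedra, so the terms $\phi$ in \eqref{parity} occur in pairs. Choose an end of $e,$ and let $f_i$ be the other edge at this end in the $i$-th triangle. The edge opposite to $e$ in the $i$-th tetrahedron forms a face with $f_i$ and $f_{i+1},$ so its label is congruent to $n_{f_i}+n_{f_{i+1}}.$ The cyclic sum of these labels is even, which proves the claim.

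For one monomial, the integrand is holomorphic in the free variables on $|z_e|\leqslant3\rho.$ We change the path of each free $z_e$ as follows.
\begin{enumerate}[(a)]
\item If $\nu_e\neq0,$ translate the segment vertically by $\ell_e$ in the direction in which the monomial decreases, and join the ends by vertical segments. Since $|\nu_e|\geqslant2,$ the translation multiplies the monomial by at most $e^{-2\pi N\ell_e|\cos2\theta|}.$
\item If $\nu_e=0,$ the integrand is odd in $z_e,$ because $w_\hbar$ is even and $\sin2y_e=\pm\sin2z_e.$ Its primitive is even. So the segment from $z_-$ to $z_+$ may be replaced by the vertical segment from $-z_-$ to $z_+.$
\end{enumerate}
To each point $z'_e$ of the new path we attach a point $z_e$ of the old one. In (a) it is the point on the same vertical line, and in (b) it is an endpoint at which $|\Im z_e|$ is largest. For the edges that are not free, nothing is moved. With $h_e$ the imaginary part of the old point, we always have $|\Im z'_e|\leqslant\ell_e+|h_e|.$ The monomial at the new point is at most its value at the old point, and $|\Re z_e'|=\rho$ on all the vertical segments.

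The new paths depend only on the signs of the $\nu_e.$ For each pattern of signs, we sum the monomials using \eqref{Sig}. Then we apply Lemma \ref{local} (3) and (4) to the regular tetrahedra, and the bound on $R$ together with $v_8\leqslant V(\ii\boldsymbol\ell_\Delta)$ to the exceptional ones. Apart from the factors $|\sin2y_e|\leqslant Ce^{2|h_e|},$ the integrand is
\begin{equation}\label{total}
\preceq\sum_\Delta V(\ii\boldsymbol\ell_\Delta)-\sum_eG_e-\sum_e\Big(\frac{d_e}8-2\pi\Big)|h_e|,
\end{equation}
where
$$G_e=\begin{cases}2\pi\ell_e&\text{if $e$ is free and $z'_e$ is on a translated segment,}\\ \rho^2/2&\text{if $e$ is free and $z'_e$ is on a vertical segment,}\\ c/6&\text{if $e$ is not free.}\end{cases}$$
In the last case, we have shared the loss $c$ of each exceptional tetrahedron among its six edges.

By \eqref{d0}, $G_e\geqslant2\pi\ell_e$ in all cases. By \eqref{volume} and $d_e\geqslant60,$ the quantity \eqref{total} is at most $\Vol(M)-\sum_e|h_e|.$ The last sum absorbs the sines and makes the integrals over $I_\infty$ converge. Hence $\TV_b(M)\preceq\Vol(M),$ which proves (1).
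\medskip

For (2), let $|\psi|<\frac\pi2$ and $t>0.$ The disk $\Re(e^{\ii\psi}/\hbar)>t$ lies in a bounded part of a closed subsector of $|\arg\hbar|<\pi.$ By (1) and Proposition \ref{conv}, the left hand side $f$ of \eqref{expn} has its Gevrey expansion uniformly on this disk. By the Nevanlinna--Sokal theorem\,\cite{So}, $B$ continues holomorphically along the ray $\arg\zeta=\psi,$ and on the disk
$$f(\hbar)=c_0+\int_0^{e^{\ii\psi}\infty}e^{-\zeta/\hbar}B(\zeta)\,d\zeta.$$
For a given $b,$ take $\psi=\arg b$ and $t$ small.
\end{proof}

\section{Relationship with the original Turaev--Viro invariants}\label{secroot}

Let $r$ be odd, $\varepsilon=(-1)^{\frac{r+1}2},$ $\{n\}=2\sin\frac{2\pi n}r$ and $\{n\}!=\prod_{k=1}^n\{k\}.$ A coloring $\boldsymbol a:E\to\{0,\dots,r-2\}$ is \emph{admissible} if, on each face, the colors satisfy the triangle inequalities and have an even sum at most $2(r-2).$ On a tetrahedron, put $T_i=\frac12\tau_i(\boldsymbol a),$ $Q_j=\frac12\eta_j(\boldsymbol a)$ for $j\leqslant3,$ and $Q_4=r-2.$ Then\,\cite[Section 2]{MWY}
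\begin{gather*}
\TV_r(M)=\sum_{\boldsymbol a}\prod_e(-1)^{a_e}\frac{\{a_e+1\}}{\{1\}}\prod_\Delta|\Delta|_{\boldsymbol a},\\
|\Delta|_{\boldsymbol a}=\frac{\varepsilon\{1\}}r\sum_{m=\max T_i}^{\min Q_j}\frac{\sqrt{\prod_{i,j}\{Q_j-T_i\}!}}{\prod_i\{m-T_i\}!\prod_j\{Q_j-m\}!}.
\end{gather*}
The square root is a product over the four faces. We choose it once for each triangle of $\mathcal T,$ positive when possible. These choices do not affect $\TV_r(M).$

In this section $b=\ii\sqrt{2/r},$ so that $\hbar=-\frac2r$ and $N=\frac r{2\pi}.$ We put
$$y_e=\frac\pi r(a_e+1)-\frac\pi2\qquad\text{and}\qquad\xi=\frac{2\pi}r\Big(m+\frac74\Big)-\frac{7\pi}4.$$
Then $x_1,\dots,x_8$ are non-negative with sum $2\pi.$ We use the following result of Belletti, Detcherry, Kalfagianni and Yang.

\begin{proposition}[{\cite[Theorem 1.2, Lemma 3.5 and their proofs]{BDKY}}]\label{BD}
Each summand of $|\Delta|_{\boldsymbol a}$ has absolute value at most $r^Ce^{N\tilde U(\boldsymbol y,\xi)}.$ On the real simplex $x_1,\dots,x_8\geqslant0,$ the function $\tilde U$ attains its maximum $v_8$ only at $(\boldsymbol y,\xi)=0.$
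\end{proposition}

\begin{proof}[Proof of Theorem \ref{root}]
Let $\mathcal P=x_0+\frac{2\pi}r\mathbb Z\subset\mathbb R$ and $\omega(x)=e^{\ii r(x-x_0)}.$ Let $I$ be an interval with $\omega=-1$ at its ends, and let $\gamma_\pm$ be paths with the same ends in the upper and lower half-planes. For $F$ holomorphic between these paths, the Residue Theorem gives the Abel--Plana formula
\begin{equation}\label{AP}
\frac{2\pi}r\sum_{x\in\mathcal P\cap I}F(x)=\int_IF\,dx+\int_{\gamma_+}\frac{F\omega}{1-\omega}\,dx+\int_{\gamma_-}\frac{F\omega^{-1}}{1-\omega^{-1}}\,dx.
\end{equation}
We take each $\gamma_\pm$ to be three sides of a rectangle of height $t.$ On the vertical sides the kernel has absolute value at most $1.$ On the horizontal side it is $\omega^{\pm1}(1+O(e^{-rt})),$ and $|\omega^{\pm1}|=e^{-2\pi Nt}.$

With $\beta=\sqrt{2/r},$ we have $S_\beta((n+1)\beta)=\beta\{n\}!.$ That is,
$$s^*_\hbar\Big(\frac{2\pi}r\big(n+\tfrac12\big)\Big)=\frac1{\beta\,\{n\}!}.$$
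So near $(\boldsymbol y,\xi)=0,$ the summand of $|\Delta|_{\boldsymbol a}$ is exactly $K^*_\hbar(\boldsymbol y,\xi).$

Suppose that all six $|y_k|\leqslant\rho.$ Apply \eqref{AP} to the terms with $|\xi|\leqslant\rho_1,$ with $t=\frac{\rho_1}6.$ By Lemma \ref{local} (1), (2) and (3),
$$|\Delta|_{\boldsymbol a}=\mathcal D_r^{-1}w_\hbar(\boldsymbol y)+O\big(e^{N(v_8-c)}\big).$$
If some $|y_k|>\rho,$ then $|\Delta|_{\boldsymbol a}=O(e^{N(v_8-c)})$ by Proposition \ref{BD}. Here we decrease the universal constant $c$ if necessary, and increase $d_0$ so that \eqref{d0} still holds.

The reductions modulo $2$ of the colorings are the $2$-cycles of the spine dual to $\mathcal T,$ and there are $|H_2(M;\mathbb Z/2)|$ of them. Fix one, so that each $y_e$ runs through a progression of step $\frac{2\pi}r.$ Split the sum according to which $|y_e|$ are at most $\rho,$ and multiply out. Define regular tetrahedra and free edges as before. The color of a free edge can then vary within $|y_e|\leqslant\rho$ without affecting admissibility.

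Apply \eqref{AP} to each free edge, with $t=\ell_e.$ The summand is odd in $y_e,$ since $\{a_e+1\}=-2\sin2y_e.$ So the integral over $I$ reduces to a piece within $O(\frac1r)$ of $\pm\rho.$ The estimate \eqref{total} now holds with $\boldsymbol h=0,$ up to powers of $r.$ The second inequality in \eqref{d0} is strict. Hence, up to an error $O(e^{N(\Vol(M)-\epsilon)})$ with $\epsilon>0,$ the only terms left are those in which all tetrahedra are regular and all $y_e$ lie on horizontal sides. With an error of the same kind, we may replace the kernels there by $\omega^{\pm1}.$

For the progression of the edge $e,$ we have $\omega=(-1)^{a_e+1}\ii^re^{\ii ry_e},$ and so
$$(-1)^{a_e}\{a_e+1\}\,\omega=-2\ii\varepsilon\sin2y_e\ e^{-2\ii y_e/\hbar}.$$
By the substitution $y_e\mapsto-y_e,$ the lower side contributes the same as the upper side. Therefore each parity class contributes, up to the same error,
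$$\frac{\mathcal D_r^{|E|-|T|}}{(2\pi\ii b)^{|E|}}\int\prod_e\Big(-4\ii\sin2y_e\ e^{-2\ii y_e/\hbar}\Big)\prod_\Delta w_\hbar(\boldsymbol y_\Delta)\,d\boldsymbol y,$$
where $y_e$ runs along the part of $\ii\ell_e+L_b$ with $|\Re y_e|\leqslant\rho.$

The phase $\sum_\Delta V(\boldsymbol y_\Delta)+2\pi\ii\sum_ey_e$ has a critical point at $\ii\boldsymbol\ell,$ with value $\Vol(M).$ By Lemma \ref{local} (4), this is the unique maximum of its real part on the contour, and it is non-degenerate. So Proposition \ref{saddle} applies, and the coefficients come from substituting $\boldsymbol y=\ii\boldsymbol\ell+\ii b\boldsymbol t$ and integrating formally over $\boldsymbol t\in\mathbb R^E.$ By Lemma \ref{local} (3), this is the same formal computation that expands \eqref{Z2} for real $b,$ with the $\xi_\Delta$ integrated first. Its result is therefore $\sum c_n\hbar^n.$ Since $|E|-|T|=\chi(M),$ the expansion follows. The last assertion is then Theorem \ref{main} (2).
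\end{proof}

\end{document}
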